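\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\setlist{label=(\arabic*), itemsep=.2ex, topsep=1ex}

\newcommand{\Ints}{\mathbb{Z}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DA}{\mathcal{D}}
\newcommand{\Bad}{\mathcal{B}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cf}[1]{\mathbf{1}\{#1\}}
\newcommand{\toi}{\to\infty}
\newcommand{\rx}{\epsilon}

\begin{document}
\begin{center}
\textbf{ON THE RATIO RENEWAL THEOREM AND THE MARTIN BOUNDARY\\ OF AN ARBITRARY RANDOM WALK}\\[1ex]
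Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
This paper gives a necessary and sufficient condition for the Ney--Spitzer description of the Martin boundary to hold for an irreducible transient random walk on $\Ints^d$. Nothing is assumed about moments, symmetry, or attraction to a stable law. If $F$ is the step distribution and $G$ the Green function, then all the functions in the Martin boundary are harmonic if and only if $F(x)=o(G(x))$. The boundary is the one found by Ney and Spitzer if and only if Cram\'er's condition holds together with an exponentially weighted form of $F(x)=o(G(x))$. For a walk that is centered, symmetric, or without exponential moments, $G(x+y)/G(x)\to1$ for all $y$ if and only if $F(x)=o(G(x))$, and this is extended to $\Reals^d$. Thus, unlike the Strong Renewal Theorem, the ratio theorem is decided by the first term of the renewal series. Sharp explicit conditions are derived for walks in the domain of attraction of a stable law.
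\end{abstract}

\section{Introduction}\label{s:intro}
For an irreducible transient random walk on $\Ints^d$ with step distribution $F$, let $G=\sum_{n\ge0}F^{*n}$ be the Green function, or renewal measure. The Ratio Renewal Theorem (RRT) will be said to hold if for each $u\in S^{d-1}$ there is $\vartheta(u)\in\Reals^d$ with $\sum_zF(z)e^{\ip{\vartheta(u)}z}=1$, such that for every $y\in\Ints^d$,
\begin{align}\label{e:RRT}
\frac{G(x-y)}{G(x)}\to e^{\ip{\vartheta(u)}y}\qquad\text{as } |x|\toi,\ x/|x|\to u.
\end{align}
The limit points of the ratio in \eqref{e:RRT} form the Martin boundary of the walk. They govern how the walk behaves when it is conditioned to visit a distant point, and how it hits distant finite sets. The \emph{minimal} boundary has been known for every $F$ since 1960: it consists of exponentials \cite{Deny,DSW}. The RRT says that the full boundary contains nothing else and that it is reached along directions.

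Two routes to the RRT are classical; see \cite{Woess}, \S25. Ney and Spitzer \cite{NS} proved it for walks with drift whose moment generating function is finite in a neighborhood of the set where it is at most 1. For walks attracted without centering to a stable law, it follows with $\vartheta\equiv0$ from the Strong Renewal Theorem (SRT), which gives the exact asymptotics of $G$, provided the limit there is positive and continuous. Sufficient conditions for the multivariate SRT are given in \cite{Spitzer,Williamson,Uchiyama,Chi,Berger}, and necessary and sufficient ones for $d=1$ in \cite{CD}. Both routes apply a local limit theorem to the ``big-$n$'' part of $\sum_n F^{*n}$ and need hypotheses that remove the ``small-$n$'' part. Some hypothesis is needed, since the boundary can have nonminimal points even for $d=1$ \cite{CS}. For one-sided renewal sequences, the ratio problem goes back to \cite{dBE,GOR}. To the author's knowledge, no characterization of the RRT on $\Ints^d$ has been available, even for symmetric walks with finite variance.

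The starting point of this paper is the work of Chi \cite{Chi}, where the SRT is reduced to the negligibility of an unbounded number of terms $F^{*n}(x)$. It will be shown that for ratios only the term $n=1$ matters, and that this is so for every $F$. The boundary consists of harmonic functions if and only if
\begin{align}\label{e:one-step}
F(x)=o(G(x)),\qquad |x|\toi,
\end{align}
and the RRT is equivalent to Cram\'er's condition together with a weighted form of \eqref{e:one-step}. These conditions involve $G$, but any lower bound for $G$ can be used to verify them, and crude ones often suffice. As a result, the boundary is identified for large classes of walks for which $G$ has no regular asymptotics.

No limit theorem for $F^{*n}$ enters the proofs of the two characterizations. They use the exchangeability of the steps of a path with a given endpoint. Under \eqref{e:one-step}, replacing a long step by a whole path with the same displacement increases weight by a large factor. The difficulty is that the replacement is far from injective. It is overcome by ranking steps according to their probabilities rather than their lengths. With this ranking, the inserted path is statistically different from the rest, so there are few places where it could end. The treatment of the big-$n$ contribution by large deviations follows an idea of \cite{FM,IR}.

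Section \ref{s:main} states the results and Section \ref{s:outline} outlines the proof of the main one. Section \ref{s:bounds} proves the inequality on which everything rests. Sections \ref{s:big-n} and \ref{s:small-n} treat the big-$n$ and small-$n$ contributions, and Section \ref{s:other} contains the remaining proofs.

The following notation is used. The Euclidean norm is $|\cdot|$, and $e_1,\ldots,e_d$ is the standard basis. The relation $f\ll g$ means $f=O(g)$, and $f\asymp g$ means $f\ll g\ll f$. The restrictions of $F$ to $\{|z|>R\}$ and $\{|z|\le R\}$ are $F^{>R}$ and $F^{\le R}$. Finally, $H=G*G=\sum_{n\ge0}(n+1)F^{*n}$, and $H_R$ is the same function formed from $F^{\le R}$.

\section{Main results}\label{s:main}
\subsection{Exponentials and the Martin boundary}
Except in Theorem \ref{t:Rd}, $F$ is a nonnegative function on $\Ints^d$ of total mass at most 1, such that $0<G(x)<\infty$ for all $x$. Thus the walk is irreducible and transient, and killing is allowed. Put
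\[
K_x(y)=G(x-y)/G(x).
\]
A \emph{boundary function} is a pointwise limit of $K_x$ along a sequence with $|x|\toi$, and the Martin boundary is the set of boundary functions. A function $K>0$ is \emph{harmonic} if $K(y)=\sum_zF(z)K(y+z)$ for all $y$. Define
\[
\varphi(\theta)=\sum_zF(z)e^{\ip\theta z}\in(0,\infty],\qquad
D=\{\theta:\varphi(\theta)\le1\},\qquad h(x)=\sup_{\theta\in D}\ip\theta x.
\]
The set $D$ is compact and convex (Lemma \ref{l:log}) and contains 0. By the Choquet--Deny theorem \cite{Deny}, the positive harmonic functions are the mixtures of the exponentials $e^{\ip\theta\cdot}$ with $\varphi(\theta)=1$.

\emph{Cram\'er's condition} is said to hold if
\begin{align}\label{e:Cramer}
\varphi(\theta)=1\quad\text{for all }\theta\in\partial D,
\end{align}
where $\partial D$ is the boundary of $D$ in $\Reals^d$. If $F$ is a probability distribution that has mean zero, is symmetric, or has no finite exponential moment, then $D=\{0\}$ and \eqref{e:Cramer} holds. Since $\varphi$ is strictly convex where it is finite, \eqref{e:Cramer} implies that $\partial D$ contains no segment. Then for $x\ne0$ there is a unique $\theta_x\in D$ with $\ip{\theta_x}x=h(x)$. It lies in $\partial D$, depends continuously on $x/|x|$, and equals $\nabla h(x)$.

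\subsection{Necessary and sufficient conditions}
\begin{theorem}[RRT]\label{t:RRT}
The RRT holds if and only if \eqref{e:Cramer} holds and, for every $\delta>0$,
\begin{align}\label{e:weighted}
\sup_{z\in\Ints^d}F(z)\,e^{\ip{\theta_x}{z-x}-\delta|z-x|}=o(G(x)),\qquad|x|\toi.
\end{align}
In this case $\vartheta(u)=\theta_u$, and the Martin boundary is $\{e^{\ip\theta\cdot}:\theta\in\partial D\}$.
\end{theorem}

The term $z=x$ of \eqref{e:weighted} is \eqref{e:one-step}. The meaning of that condition by itself is as follows.

\begin{theorem}\label{t:harmonic}
Every boundary function is harmonic if and only if $F(x)=o(G(x))$.
\end{theorem}

\begin{cor}\label{c:point}
\begin{enumerate}
\item If $F$ is a probability distribution, then the following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item The Martin boundary is a single point.
\item $G(x+y)/G(x)\to1$ as $|x|\toi$, for every $y$.
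\item $D=\{0\}$ and $F(x)=o(G(x))$.
\end{enumerate}
\item If $d=1$, then the RRT holds if and only if $F(x)=o(G(x))$.
\end{enumerate}
\end{cor}

\begin{remark}
\begin{enumerate}
\item The proof of Theorem \ref{t:harmonic} applies to any countable abelian group, with balls replaced by an exhausting sequence of finite sets.
\item By the last exit decomposition, (b) implies that for each finite set $E$, the walk hits $x+E$ with probability asymptotic to $\mathrm{Cap}(E)\,G(x)$, where $\mathrm{Cap}$ is the capacity for the walk.
\end{enumerate}
\end{remark}

The next result clarifies the role of \eqref{e:weighted}. It is needed only to exclude a sparse set of points, but in general it cannot be reduced to \eqref{e:one-step}. Part (1) is a distribution-free counterpart of the renewal theorems off a set of density zero in \cite{GL,Williamson}.

\begin{prop}\label{p:role}
\begin{enumerate}
\item Under \eqref{e:Cramer}, there is a set $E\subset\Ints^d$ of density zero such that $K_x(y)-e^{\ip{\theta_x}y}\to0$ for every $y$, as $|x|\toi$ with $x\notin E$.
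\item There is a probability distribution on $\Ints^2$ that satisfies \eqref{e:one-step} and \eqref{e:Cramer} but not the RRT.
\end{enumerate}
\end{prop}

\subsection{Applications}
\begin{prop}\label{p:cases}
The RRT holds in each of the following cases.
\begin{enumerate}
\item $\varphi$ is finite in a neighborhood of $D$.
\item Condition \eqref{e:Cramer} holds, $F>0$, and there is a continuous $\sigma:S^{d-1}\to\Reals^d$ such that $F(x-y)/F(x)-e^{\ip{\sigma(x/|x|)}y}\to0$ as $|x|\toi$, for every $y$.
\item The walk is weakly transient, that is, $\sum_nnF^{*n}(0)=\infty$.
\item $F$ is a probability distribution and a nonincreasing function of $|x|$.
\end{enumerate}
In cases (3) and (4) the Martin boundary is a single point.
\end{prop}

Case (1) is the theorem of Ney and Spitzer. Case (2) shows that for regular tails, Cram\'er's condition alone is necessary and sufficient. It covers exponential tails with a subexponential prefactor, as in \cite{AIOV}, even when $\partial D$ touches the boundary of $\{\varphi<\infty\}$ and the tilted laws have no moments. With $\sigma\equiv0$, it shows that a probability distribution with $F(x+y)/F(x)\to1$ has a one-point boundary, whatever its drift.

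Following \cite{Chi}, write $F\in\DA_0(\alpha)$ if $F$ is a probability distribution and $F^{*n}(a_n\,\mathrm{d}x)$ converges weakly to a nondegenerate $\alpha$-stable law for some $a_n>0$. Let $\psi$ be the density of the limit, and let $A$ be increasing and regularly varying with $A(a_n)\sim n$.

\begin{theorem}\label{t:stable}
Let $F\in\DA_0(\alpha)$ with $\alpha<d$ and $\psi(0)>0$. The Martin boundary is a single point if
\begin{align}\label{e:stable}
\sum_nna_n^{-d}=\infty\qquad\text{or}\qquad F(x)=o\big(A(|x|)/|x|^d\big).
\end{align}
On the other hand, if $\sum_nna_n^{-d}<\infty$, then there is $F'\in\DA_0(\alpha)$, with norming constants of the same order and with $F'(x)\le F(x)+A(|x|)/|x|^d$ for $x\ne0$, that has a nonharmonic boundary function.
\end{theorem}

In particular, every centered walk with finite variance on $\Ints^3$ or $\Ints^4$ has a one-point boundary. For $d\ge5$ it suffices that $F(x)=o(|x|^{2-d})$, and $o$ cannot be replaced with $O$. By comparison, the results on the SRT in \cite{Uchiyama} and \cite{Chi}, Prop.~2.5, assume an extra logarithmic condition for $d=4$, and for $d\ge5$ they assume at least that the whole tail $F\{|z|>s\}$ is $o(s^{2-d})$. For $\alpha<2$, the second condition in \eqref{e:stable} is weaker than Williamson's condition $F(x)\ll1/(|x|^dA(|x|))$ by a factor of nearly $A(|x|)^2$.

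\begin{example}
Let $d\ge2$ and $F(x)=\prod_ip(x_i)$, where $p>0$ is a symmetric probability distribution on $\Ints$ with $p(j)\sim c|j|^{-1-\alpha}$, $0<\alpha<2$. Then the boundary is a single point if and only if $\alpha\ge(d-1)/2$. Indeed, $p^{*n}(0)\asymp n^{-1/\alpha}$, so
\[
\sum_jH(je_i)=\sum_n(n+1)p^{*n}(0)^{d-1}
\]
is infinite exactly when $\alpha\ge(d-1)/2$. As $|x_i|\toi$, $F(x-je_i)/F(x)\to1$. So if the sum is infinite, \eqref{e:one-step} follows from Lemma \ref{l:jump}. If it is finite, use the bound $p^{*n}(j)\ll np(j)$, which follows from \cite{Berger}, Th.~2.4, for $|j|\ge n^{1/\alpha}$ and from the local limit theorem otherwise. It gives $G(je_1)\ll p(j)\asymp F(je_1)$. In the corresponding example for the SRT (\cite{Chi}, Example 2.9), the critical value $\alpha=(d-1)/2$ lies on the side of failure. \qed
\end{example}

Finally, the case $D=\{0\}$ extends to distributions on $\Reals^d$ with any lattice-nonlattice composition. Let $B$ be the open unit ball.

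\begin{theorem}\label{t:Rd}
Let $F$ be a probability distribution on $\Reals^d$ with $\int e^{\ip\theta z}F(\mathrm{d}z)>1$ for all $\theta\ne0$. Suppose that $U=\sum_{n\ge0}F^{*n}$ is locally finite and that its support is a group $\Gamma$, with Haar measure $\lambda$. Then the following are equivalent as $|x|\toi$ in $\Gamma$.
\begin{enumerate}
\item $U(x+E)/U(x+B)\to\lambda(E)/\lambda(B)$ for every bounded Borel set $E\subset\Gamma$ whose boundary in $\Gamma$ is $\lambda$-null.
\item $F(x+B)=o(U(x+B))$.
\end{enumerate}
\end{theorem}

\section{Outline of proof}\label{s:outline}
\subsection{Preliminaries}
Clearly $F^{*k}*G\le G$ for all $k$. Decomposing at the first visit to $x$ gives $G(x)\le G(0)$ and
\begin{align}\label{e:super}
G(x)G(y)\le G(0)G(x+y).
\end{align}
Hence $G(-y)/G(0)\le K_x(y)\le G(0)/G(y)$, and the functions $K_x$ form a precompact family. For $\theta\in D$, the tilted law $F_\theta(z)=F(z)e^{\ip\theta z}$ has mass at most 1 and Green function $G(x)e^{\ip\theta x}$. Therefore
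\begin{align}\label{e:upper}
F(x)e^{h(x)}\le1,\qquad G(x)e^{h(x)}\le G(0).
\end{align}
The next three lemmas are standard, but proofs are included because $F$ is arbitrary.

\begin{lemma}\label{l:log}
$D$ is compact and convex, and $G(x)=e^{-h(x)+o(|x|)}$ as $|x|\toi$.
\end{lemma}
\begin{proof}
By \eqref{e:super}, $f=-\ln(G/G(0))$ is subadditive, hence Lipschitz. So there is a sublinear function $g$ on $\Reals^d$ with $g\le f$ on $\Ints^d$ and $f(x)=g(x)+o(|x|)$. It is the support function of the compact convex set $D'=\{\theta:\ip\theta\cdot\le g\}$. By \eqref{e:upper}, $D\subset D'$. If $\theta\in D'$, then $G(x)e^{\ip\theta x}\le G(0)$ for all $x$. If in addition $\varphi(\theta)>1$, then $F_\theta$ gives mass $m>1$ to some ball $\{|z|\le R\}$, and $m^n\le\sum_{|x|\le Rn}G(x)e^{\ip\theta x}\ll n^d$, which is absurd. Thus $D=D'$ and $g=h$.
\end{proof}

\begin{lemma}\label{l:slope}
Let $\Phi>0$ on $\Ints^d$, and let $\sigma:\Reals^d\setminus\{0\}\to\Reals^d$ be continuous and homogeneous of degree 0. Suppose $\Phi(x-y)/\Phi(x)-e^{\ip{\sigma(x)}y}\to0$ for every $y$. Then for each $\delta>0$ there is $\rho\in(0,1/2)$ such that for large $|x|$,
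\begin{align}\label{e:slope}
\big|\ln(\Phi(z)/\Phi(x))-\ip{\sigma(x)}{x-z}\big|\le\delta|x-z|\quad\text{if }|z-x|\le\rho|x|.
\end{align}
Moreover, $\Phi(x)=e^{-g(x)+o(|x|)}$ with $g(x)=\ip{\sigma(x)}x$, and $\nabla g=\sigma$ off the origin.
\end{lemma}
\begin{proof}
For \eqref{e:slope}, add the increments of $\ln\Phi$ along a shortest nearest-neighbor path from $x$ to $z$. For the formula for $\Phi$, add them along a shortest path from 0 to $x$ that stays within bounded distance of the segment $[0,x]$. Rescaling \eqref{e:slope} then shows that $g$ is differentiable with gradient $\sigma$.
\end{proof}

\begin{lemma}\label{l:jump}
If $|x|>2R$, then $G(x)\ge\sum_{|y|\le R}F(x-y)H_R(y)$. Hence, along any sequence with $|x|\toi$ and $F(x)>0$,
\[
\liminf\frac{G(x)}{F(x)}\ge\sum_yH(y)\liminf\frac{F(x-y)}{F(x)}.
\]
\end{lemma}
\begin{proof}
Keep only the trajectories with exactly one step longer than $R$, and note that $H_R\uparrow H$.
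\end{proof}

A \emph{path} is a finite sequence $(z_1,\ldots,z_n)$ of steps in $\Ints^d$. Its \emph{weight} is $\prod_iF(z_i)$ and its \emph{sum} is $\sum_iz_i$. The paths with sum $x$ have total weight $G(x)$. Dividing by $G(x)$ defines a probability $\PP_x$, under which the length of the path is denoted by $T$ and its steps by $Z_1,\ldots,Z_T$. Given $T$ and the unordered collection of steps, the order of the steps is uniformly random. Also,
\begin{align}\label{e:first}
\PP_x\{Z_1=a\}=F(a)K_x(a).
\end{align}
Hoeffding's inequality \cite{Hoeffding} will be used in the following form. In a sample of size $L$, drawn with or without replacement, the proportion of marked items exceeds its mean by $t$ or more with probability at most $e^{-2t^2L}$. The same bound holds for deviations below the mean.

\subsection{Components of proof}
Assume \eqref{e:Cramer}. Fix $a$ with $F(a)>0$ and $\tau\in(0,1)$. For $x\ne0$, let $\nu$ be the proportion of the steps of the path that are equal to $a$, and define
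\[
\Bad_x=\{|\nu-F_{\theta_x}(a)|>3\tau\}.
\]

\begin{prop}[Big-$n$ contribution]\label{p:big-n}
For every $\kappa>0$, $\PP_x(\Bad_x,\ T\ge\kappa|x|)\to0$ as $|x|\toi$.
\end{prop}

\begin{prop}[Small-$n$ contribution]\label{p:small-n}
If \eqref{e:weighted} holds for every $\delta>0$, then
\[
\lim_{\kappa\to0}\limsup_{|x|\toi}\PP_x(\Bad_x,\ T<\kappa|x|)=0.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:RRT}]
Suppose \eqref{e:Cramer} and \eqref{e:weighted} hold. By the two propositions, $\PP_x(\Bad_x)\to0$ for every $\tau$. By exchangeability and \eqref{e:first}, $\EE_x\nu=F(a)K_x(a)$. Hence $K_x(a)-e^{\ip{\theta_x}a}\to0$ whenever $F(a)>0$. Every $y$ is a finite sum of such points $a$, and
\begin{align}\label{e:cocycle}
K_x(y+y')=K_x(y)K_{x-y}(y').
\end{align}
Since $\theta_{x-y}-\theta_x\to0$, this gives \eqref{e:RRT} with $\vartheta(u)=\theta_u$. Each point of $\partial D$ lies on a supporting hyperplane and so equals $\theta_u$ for some $u$. The description of the boundary follows.

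Conversely, suppose the RRT holds. By a diagonal argument, $\vartheta$ is continuous and $K_x(y)-e^{\ip{\vartheta(x/|x|)}y}\to0$. By Lemmas \ref{l:log} and \ref{l:slope}, $h$ is differentiable off the origin with gradient $\vartheta$. So $\vartheta(u)$ is the only maximizer of $\ip\cdot u$ on $D$. Thus $\partial D=\vartheta(S^{d-1})$ and \eqref{e:Cramer} holds. All the boundary functions are harmonic, so \eqref{e:one-step} holds by Theorem \ref{t:harmonic}. Given $\delta$, take $\rho$ as in Lemma \ref{l:slope} with $\Phi=G$. Uniformly for $|z-x|\le\rho|x|$,
\[
F(z)=o(G(z))=o\big(G(x)e^{\ip{\theta_x}{x-z}+\delta|x-z|}\big).
\]
For the other $z$, Lemma \ref{l:log} and $F_{\theta_x}(z)\le1$ give
\begin{align}\label{e:far}
\sup_{|z-x|>\rho|x|}F(z)e^{\ip{\theta_x}{z-x}-\delta|z-x|}\le e^{-h(x)-\delta\rho|x|}=o(G(x)).
\end{align}
This proves \eqref{e:weighted}.
\end{proof}

\section{Basic bounds}\label{s:bounds}
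\subsection{Tightness of the first step}
For $R>0$ define
\begin{gather*}
\rx(R)=\sup_{|z|>R}\frac{F(z)}{G(z)},\qquad
\eta(R)=\sum_wF(w)\,\cf{F(w)\le\textstyle\sup_{|z|>R}F(z)},\\
\beta(R)=\sup_x\frac{(F^{>R}*G)(x)}{G(x)}=\sup_x\PP_x\{T\ge1,\ |Z_1|>R\}.
\end{gather*}
By dominated convergence, $\eta(R)\to0$ as $R\toi$ for every $F$.

\begin{prop}\label{p:tight}
For all $x$, $R$ and $N\ge1$,
\begin{align}
\PP_x\{1\le T\le N,\ |Z_1|>R\}&\le N\rx(R),\label{e:short}\\
\beta(R)&\le20\max\{\eta(R),\ \rx(R)^{1/3}\}.\label{e:tight}
\end{align}
\end{prop}

\begin{proof}
Write $\rx=\rx(R)$ and $\eta=\eta(R)$. Since $F^{>R}*F^{*(n-1)}\le\rx\,G*F^{*(n-1)}\le\rx G$ for each $n\ge1$, \eqref{e:short} holds. To prove \eqref{e:tight}, put $b=4\max\{\eta,\rx^{1/3}\}$. It can be assumed that $0<b\le1/5$, as otherwise the bound is trivial. Say that a step $w$ is \emph{$t$-rare} if $F(w)\le t$.

\emph{Step 1: most paths to $z$ have few steps as rare as $z$.} Fix $z$ with $|z|>R$ and $t=F(z)>0$. Call a path of length $j$ with sum $z$ \emph{lean} if fewer than $bj$ of its steps are $t$-rare. Let $G^\flat(z)$ be the total weight of the lean paths.

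Consider the paths of length $j$ with sum $z$ that are not lean. By symmetry, their weight is at most $1/b$ times the weight of those among them whose last step is $t$-rare. That last step is determined by the preceding ones and contributes a factor at most $F(z)$. At least $bj-1$ of the preceding $j-1$ steps are $t$-rare. The $t$-rare points have $F$-mass at most $\eta\le b/4$. So by the exponential Markov inequality, such sequences of $j-1$ steps have total weight at most
\[
e^{1-bj}\,(1+(e-1)\eta)^{j-1}\le e^{1-bj/2}.
\]
Summing over $j\ge1$ gives $G(z)-G^\flat(z)\le6b^{-2}F(z)\le6b^{-2}\rx\,G(z)\le G(z)/2$. Hence
\begin{align}\label{e:lean}
F(z)\le2\rx\,G^\flat(z).
\end{align}

\emph{Step 2: a random ordering has few breaks.} Call $j\in\{1,\ldots,T-1\}$ a \emph{break} if there is $t$ such that fewer than $bj$ of the first $j$ steps, and at least $3b(T-j)$ of the last $T-j$ steps, are $t$-rare. Let $J$ be the number of breaks.

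Condition on $T\ge2$ and on the unordered collection of steps. Let $t_*$ be the least $t$ for which at least $2bT$ steps are $t$-rare. The steps with $F\le t_*$ then make up a proportion at least $2b$ of all steps, and those with $F<t_*$ a proportion less than $2b$. If $j$ is a break with $t\ge t_*$, then fewer than $bj$ of the first $j$ steps have $F\le t_*$. If it is a break with $t<t_*$, then at least $3b(T-j)$ of the last $T-j$ steps have $F<t_*$. By Hoeffding's inequality, $j$ is a break with conditional probability at most $e^{-2b^2j}+e^{-2b^2(T-j)}$. Therefore
\begin{align}\label{e:breaks}
\EE_xJ\le b^{-2}.
\end{align}

\emph{Step 3: replacing the first step.} Let $E$ be the event that $T\ge2$, $|Z_1|>R$, and at least $3b(T-1)$ of the steps $Z_2,\ldots,Z_T$ are $F(Z_1)$-rare. Let $V(z)$ be the total weight of the paths with sum $x-z$ that have some length $m\ge1$ and at least $3bm$ steps that are $F(z)$-rare. By \eqref{e:lean},
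\[
G(x)\PP_x(E)=\sum_{|z|>R}F(z)V(z)\le2\rx\sum_{|z|>R,\ F(z)>0}G^\flat(z)V(z).
\]
A lean path of length $j$ with sum $z$, followed by a path counted in $V(z)$, is a path with sum $x$ that has a break at $j$. The two pieces can be recovered from the whole path and $j$. So the last sum is at most $G(x)\EE_xJ$, and \eqref{e:breaks} gives $\PP_x(E)\le2\rx b^{-2}$.

\emph{Step 4: the remaining paths.} In a path of length $T$, consider the indices $i$ for which fewer than $3b(T-1)$ of the other steps are $F(Z_i)$-rare. There are at most $3bT+1$ of them, as is seen by looking at one with the largest $F(Z_i)$. By exchangeability, $\PP_x(\{T>N,\ |Z_1|>R\}\setminus E)\le3b+1/N$. Take $N=\lceil1/b\rceil$ and use \eqref{e:short} and $\rx\le b^3/64$ to get
\[
\PP_x\{T\ge1,\ |Z_1|>R\}\le N\rx+2\rx b^{-2}+3b+1/N\le5b.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:harmonic}]
For $y\ne x$, $K_x(y)=\sum_zF(z)K_x(y+z)$, and the terms with $|z|>R$ add up to at most $\beta(R)K_x(y)$. Under \eqref{e:one-step}, $\beta(R)\to0$ by \eqref{e:tight}, so the identity passes to every limit of $K_x$.

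Conversely, suppose $F(x)\ge cG(x)$ along a sequence with $|x|\toi$, where $c>0$. Pass to a subsequence on which $K_x\to K$. Since $G(0)\ge1$, for $|x|>R$,
\[
\sum_{|z|\le R}F(z)K_x(z)\le1-F(x)K_x(x)\le1-c.
\]
Hence $\sum_zF(z)K(z)\le1-c<K(0)$, and $K$ is not harmonic.
\end{proof}

\subsection{Sequences with a biased frequency}
Let $a$ and $\tau$ be as in Section \ref{s:outline} and put $c=\tau^2/4$. Suppose that $R\ge\max\{|a|,1\}$ satisfies $\beta:=\beta(R)\le c$, and put $\delta=c/(6R)$. The \emph{word} of a path is obtained by replacing each step longer than $R$ with the symbol $*$. For a word $\omega$, let $k(\omega)$ be the number of symbols $*$. Let $v(\omega)$ be the sum of the other letters, and $W(\omega)$ the product of their values under $F$. Given $\theta\in D$, a word or path of length $L\ge1$ is \emph{biased} if its proportion of letters $a$ differs from $F_\theta(a)$ by more than $\tau$. Let $\Omega_L$ be the set of biased words of length $L$.

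\begin{lemma}\label{l:words}
For all $\theta\in D$ and $L\ge1$,
\[
\sum_{\omega\in\Omega_L}W(\omega)\,\beta^{k(\omega)}e^{\ip\theta{v(\omega)}+3\delta|v(\omega)|}\le2e^{-cL/2}.
\]
\end{lemma}
\begin{proof}
Give probability $F_\theta(z)/(1+\beta)$ to each letter $z$ with $|z|\le R$, probability $\beta/(1+\beta)$ to $*$, and the rest to a dummy letter. The probability of $a$ is within $\beta\le\tau/2$ of $F_\theta(a)$. By Hoeffding's inequality, the sum without the factor $e^{3\delta|v(\omega)|}$ is at most $2(1+\beta)^Le^{-\tau^2L/2}\le2e^{-cL}$. Since $|v(\omega)|\le RL$, that factor is at most $e^{cL/2}$.
\end{proof}

\section{Big-\emph{n} contribution}\label{s:big-n}
\begin{proof}[Proof of Proposition \ref{p:big-n}]
By \eqref{e:Cramer}, $F_{\theta_x}$ is a probability distribution. The weight of a path with sum $x$ is $e^{-h(x)}$ times its probability under independent steps with law $F_{\theta_x}$. By Hoeffding's inequality and Lemma \ref{l:log},
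\[
\PP_x(\Bad_x,\ T\ge\kappa|x|)\le\frac{e^{-h(x)}}{G(x)}\sum_{n\ge\kappa|x|}2e^{-18\tau^2n}=e^{-18\tau^2\kappa|x|+o(|x|)}\to0.\qedhere
\]
\end{proof}

\section{Small-\emph{n} contribution}\label{s:small-n}
This section proves Proposition \ref{p:small-n}. Since \eqref{e:weighted} implies \eqref{e:one-step}, Proposition \ref{p:tight} allows $R$, $\beta$, $c$ and $\delta$ to be fixed as in Lemma \ref{l:words}. By the definition of $\beta$,
\begin{align}\label{e:iterate}
(F^{>R})^{*k}*G\le\beta^kG,\qquad k\ge0.
\end{align}
Given $x$, write $\theta=\theta_x$, let the bias of words refer to this $\theta$, and put
\[
\Cone=\{z\ne0:|\theta_z-\theta|\le\delta\}.
\]
By uniform continuity on $S^{d-1}$, there is $\rho\in(0,1/(2R))$ such that
\begin{align}\label{e:cone}
z\in\Cone,\ |v|\le\rho R|z|\quad\Longrightarrow\quad|\theta_{z+v}-\theta|\le2\delta.
\end{align}
None of the constants in this section depends on $x$.

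The proof uses three lemmas. The first says that a path with few steps covers at least half of the distance with steps in $\Cone$. The other two say that such steps are incompatible with $\Bad_x$.

\begin{lemma}\label{l:off}
If $\kappa>0$ is small enough, then as $|x|\toi$,
\[
\PP_x\Big\{T<\kappa|x|,\ \sum_i|Z_i|\cf{Z_i\notin\Cone}\ge|x|/2\Big\}\to0.
\]
\end{lemma}
\begin{proof}
On the compact set $\{(u,\theta')\in S^{d-1}\times D:|\theta_u-\theta'|\ge\delta\}$, the continuous function $h(u)-\ip{\theta'}u$ is positive, because $\theta_u$ is the only maximizer. So it is bounded below there by some $c_1>0$. By \eqref{e:upper}, $F_\theta(z)\le e^{-c_1|z|}$ for $z\notin\Cone$. Hence
\[
\sum_zF_\theta(z)\exp\big(\tfrac12c_1|z|\cf{z\notin\Cone}\big)\le C_1:=1+\sum_ze^{-c_1|z|/2}.
\]
By tilting and Markov's inequality, the probability in the lemma is at most
\[
\frac{e^{-h(x)}}{G(x)}\sum_{n<\kappa|x|}C_1^n\,e^{-c_1|x|/4}.
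\]
By Lemma \ref{l:log}, this tends to 0 if $\kappa\ln C_1<c_1/4$.
\end{proof}

\begin{lemma}\label{l:long}
As $N\toi$, uniformly in $x\ne0$,
\[
\PP_x\big(\Bad_x,\ T\ge N,\ \text{some $Z_i\in\Cone$ has }\rho|Z_i|\ge T\big)\to0.
\]
\end{lemma}
\begin{proof}
By \eqref{e:weighted} and \eqref{e:upper}, there is $M<\infty$ such that $F(z)\le MG(w)e^{\ip{\theta_w}{w-z}+\delta|w-z|}$ for all $z$ and all $w\ne0$. By \eqref{e:cone},
\begin{align}\label{e:merge}
F(z)\le MG(z+v)\,e^{\ip\theta v+3\delta|v|}\qquad\text{if }z\in\Cone,\ |v|\le\rho R|z|.
\end{align}
Consider the paths in the event that have length $n\ge1/\tau$. At the cost of a factor $n$, the step $z\in\Cone$ with $\rho|z|\ge n$ can be put first. Deleting it changes the proportion of letters $a$ by at most $1/n$, so the other steps have a word $\omega\in\Omega_{n-1}$. Also $|v(\omega)|\le Rn\le\rho R|z|$. The total weight of these paths is therefore at most
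\[
n\sum_{\omega\in\Omega_{n-1}}W(\omega)\sum_{z\in\Cone,\ \rho|z|\ge n}F(z)\,(F^{>R})^{*k(\omega)}(x-z-v(\omega)).
\]
By \eqref{e:merge} and \eqref{e:iterate}, the inner sum is at most $Me^{\ip\theta{v(\omega)}+3\delta|v(\omega)|}\beta^{k(\omega)}G(x)$. By Lemma \ref{l:words}, the probability is at most $2M\sum_{n\ge N}ne^{-c(n-1)/2}$ once $N\ge1/\tau$.
\end{proof}

\begin{lemma}\label{l:medium}
Let $Y_r=T^{-1}\sum_i|Z_i|\,\cf{Z_i\in\Cone,\ r<|Z_i|<T/\rho}$. Then $\EE_x[Y_r;\Bad_x]\to0$ as $r\toi$, uniformly in $x\ne0$.
\end{lemma}
\begin{proof}
By exchangeability,
\begin{align}\label{e:Y}
\EE_x[Y_r;\Bad_x]=\sum_{z\in\Cone,\ |z|>r}|z|\,\PP_x(Z_1=z,\ T>\rho|z|,\ \Bad_x).
\end{align}
Fix $z$ in the sum and put $L=\lfloor\rho|z|\rfloor$. Let $r$ be so large that $L\ge1/\tau$ and $2e^{-2\tau^2L}\le1/2$. On the event in \eqref{e:Y}, $T\ge L+1$, and the proportion of letters $a$ among $Z_2,\ldots,Z_T$ differs from $F_\theta(a)$ by more than $2\tau$. Given $Z_1$ and the unordered collection of these steps, $(Z_2,\ldots,Z_{L+1})$ is a sample without replacement from them. So it is biased with probability at least $1/2$. The probability in \eqref{e:Y} is thus at most
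\[
2F(z)\sum_{\omega\in\Omega_L}W(\omega)\frac{((F^{>R})^{*k(\omega)}*G)(x-z-v(\omega))}{G(x)}
\le2F(z)\sum_{\omega\in\Omega_L}W(\omega)\beta^{k(\omega)}\frac{G(0)}{G(z+v(\omega))},
\]
where \eqref{e:iterate} and \eqref{e:super} were used. For $v=v(\omega)$, \eqref{e:cone} gives
\[
h(z+v)=\ip{\theta_{z+v}}z+\ip{\theta_{z+v}}v\le h(z)+\ip\theta v+2\delta|v|.
\]
Since $|v|\le|z|/2$, Lemma \ref{l:log} and \eqref{e:upper} yield $F(z)/G(z+v)\le e^{\ip\theta v+2\delta|v|+o(|z|)}$, where the $o(|z|)$ is uniform in $v$ and $x$. By Lemma \ref{l:words}, the probability in \eqref{e:Y} is at most $e^{-c\rho|z|/2+o(|z|)}$. So \eqref{e:Y} is bounded by the tail of a convergent series that does not depend on $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:small-n}]
Let $\varepsilon>0$. Choose $N$ and $r\ge1$ so that the quantities in Lemmas \ref{l:long} and \ref{l:medium} are less than $\varepsilon$. Let $\kappa\le1/(4r)$ be small enough for Lemma \ref{l:off}. A path with sum $x$ and $T\le N$ has a step longer than $|x|/(2N)$. So by exchangeability and \eqref{e:short}, $\PP_x\{T\le N\}\le N^2\rx(|x|/(2N))\to0$.

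Now take a path in $\Bad_x$ with $N<T<\kappa|x|$ that lies outside the events in Lemmas \ref{l:off} and \ref{l:long}. Its steps in $\Cone$ have total length at least $|x|/2$, and each is shorter than $T/\rho$. Those of length at most $r$ contribute at most $rT\le|x|/4$. Hence $TY_r\ge|x|/4\ge T$, that is, $Y_r\ge1$. By Markov's inequality, $\limsup_{|x|\toi}\PP_x(\Bad_x,\ T<\kappa|x|)\le2\varepsilon$.
\end{proof}

\section{Proofs of other results}\label{s:other}
\begin{proof}[Proof of Corollary \ref{c:point}]
(1) Under (a), $K_x$ converges to a function $K$, which by \eqref{e:cocycle} is an exponential $e^{\ip\theta\cdot}$. By Lemmas \ref{l:log} and \ref{l:slope}, $h=\ip\theta\cdot$, so $D=\{\theta\}$. As $0\in D$, $\theta=0$. This gives (b) and, by Theorem \ref{t:harmonic}, also (c). Clearly (b) implies (a). Under (c), every boundary function is harmonic, hence equal to 1 by the Choquet--Deny theorem.

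(2) Necessity follows from Theorem \ref{t:harmonic}. Under \eqref{e:one-step}, every boundary function is a mixture of harmonic exponentials, of which there are at most two. If there is only one, the RRT holds. Otherwise let $\theta_-<\theta_+$ be the roots of $\varphi=1$. Fix $m\in(e^{\theta_-},e^{\theta_+})$ and put $q(x)=K_x(1)$, so that $q(x+1)=1/K_x(-1)$.

Suppose $q(x)\le m<q(x+1)$ for infinitely many $x>0$. Then some boundary function has $K(1)\le m\le1/K(-1)$. By the Cauchy--Schwarz inequality, $K(1)K(-1)\ge1$, with equality only if $K$ is a single exponential. So $K(y)=m^y$, which is not harmonic, a contradiction. Hence either $q(x)\le m$ for all large $x$, or $q(x)>m$ for all large $x$. The former gives $G(x)\gg m^{-x}$, contrary to \eqref{e:upper}. Letting $m\uparrow e^{\theta_+}$ shows that $K_x(y)\to e^{\theta_+y}$ as $x\to+\infty$. The case $x\to-\infty$ follows by reflection.
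\end{proof}

\begin{proof}[Proof of Proposition \ref{p:role}(1)]
Put $f=-\ln G-h$, so that $f(x)=o(|x|)$. For $F(a)>0$ and $x\ne0$, the bounded function $\xi_a(x)=\ln K_x(a)-\ip{\theta_x}a$ equals $f(x)-f(x-a)+o(1)$. Summation by parts gives
\[
n^{-d}\sum_{x\ne0}\chi(x/n)\,\xi_a(x)\to0
\]
for Lipschitz $\chi$ with compact support. By approximation, the same holds for $\chi(x)=F_{\theta_x}(a)\cf{|x|\le1}$. Since $\sum_aF_{\theta_x}(a)e^{\xi_a(x)}=1$, for any finite subset $\Lambda$ of the support of $F$,
\[
\sum_{a\in\Lambda}F_{\theta_x}(a)\big[e^{\xi_a(x)}-1-\xi_a(x)\big]\le1-F_{\theta_x}(\Lambda)-\sum_{a\in\Lambda}F_{\theta_x}(a)\xi_a(x).
\]
Average over $0<|x|\le n$, let $n\toi$, and then enlarge $\Lambda$. By \eqref{e:Cramer} and Dini's theorem, $F_\theta(\Lambda)\to1$ uniformly on $\partial D$. The terms on the left are nonnegative, so each of them has average tending to 0. Thus $\xi_a\to0$ in density. A diagonal argument gives one set $E$ of density zero outside which $\xi_a(x-y)\to0$ for all $a$ and $y$, and \eqref{e:cocycle} finishes the proof.
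\end{proof}

\begin{proof}[Proof of Proposition \ref{p:cases}]
(1) Here $\varphi$ is continuous and bounded near $D$. So \eqref{e:Cramer} holds, and $F_\theta(z)\ll e^{-c|z|}$ uniformly in $\theta\in D$, for some $c>0$. The left side of \eqref{e:weighted} is then $O(e^{-h(x)-\min\{c,\delta\}|x|})$, and Lemma \ref{l:log} applies.

(2) By Lemma \ref{l:slope}, $F(x)=e^{-g(x)+o(|x|)}$ with $\nabla g=\sigma$, and $g\ge h$ by \eqref{e:upper}. It suffices to check \eqref{e:weighted} along sequences with $x/|x|\to u$. By \eqref{e:far}, only $|z-x|\le\rho|x|$ need be considered, with $\rho$ as small as desired.

If $g(u)>h(u)$, then $F_{\theta_x}(z)\le F(z)e^{h(z)}\le e^{-c|x|}$ for these $z$ and some $c>0$, and Lemma \ref{l:log} applies. If $g(u)=h(u)$, then $g-h$ has a minimum at $u$, so $\sigma(u)=\theta_u$. By \eqref{e:slope} with $\delta/2$, the supremum over these $z$ is at most $F(x)$ for large $|x|$. By Lemma \ref{l:jump},
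\[
\liminf G(x)/F(x)\ge\sum_yH(y)e^{\ip{\theta_u}y}=\sum_n(n+1)\varphi(\theta_u)^n=\infty.
\]

(3) Since $F^{*n}(0)\le\varphi(\theta)^n$ for all $\theta$, it follows that $\varphi\ge1$. So $F$ is a probability distribution, and $D=\{0\}$ by strict convexity. As $H(0)=\infty$, Lemma \ref{l:jump} gives \eqref{e:one-step}, and Corollary \ref{c:point} applies.

(4) By symmetry, $D=\{0\}$. If $x/|x|\to u$ and $\ip uy>0$, then $F(x-y)\ge F(x)$ eventually. By symmetry again, $\sum_{\ip uy>0}H(y)=\infty$. Conclude as in (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:stable}]
Put $\varrho(s)=A(s)/s^d$. Replacing $F$ with $(\delta_0+F)/2$ multiplies $G$ by 2 and $H$ by 4, and makes the walk strongly aperiodic. For the new walk, the local limit theorem (\cite{Stone}; see \cite{Chi}, Prop.~5.1) and $\psi(0)>0$ show that for large $n$, the $n$-step probabilities are $\asymp a_n^{-d}$ on a ball of radius $\asymp a_n$ centered at 0. Hence $G(x)\gg\varrho(|x|)$, and $H(0)=\infty$ if $\sum_nna_n^{-d}=\infty$. The first bound and Lemma \ref{l:log} give $D=\{0\}$. Under either condition in \eqref{e:stable}, \eqref{e:one-step} follows, with Lemma \ref{l:jump} used for the first. So Corollary \ref{c:point} applies.

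Now let $\sum_nna_n^{-d}<\infty$, which implies $A(s)\varrho(s)\to0$. Recall that $\sup_xF^{*n}(x)\ll a_n^{-d}$. If a probability distribution $F'$ satisfies $F'\ge F/2$, then a binomial$(n,1/2)$ number of its first $n$ steps can be taken to have law $F$. So $\sup_xF'^{*n}(x)\ll a_n^{-d}$ uniformly in $F'$. With constants independent of $F'$, it follows that
\[
\sup_xH'(x)\ll1,\qquad\sum_{|x|\le2s}G'(x)\ll\sum_n\min\{1,s^da_n^{-d}\}\ll A(s).
\]
In particular, for large $s$, some $x$ with $s\le|x|\le2s$ has $G'(x)\ll\varrho(|x|)$.

Choose points $x_k$ inductively. Put $p_k=\varrho(|x_k|)$ and $\mu_k=\sum_{j\le k}p_j(\delta_{x_j}+\delta_{-x_j})$, and let $F^{(k)}$ be $F/2+\mu_k$ with the missing mass placed at 0. Take $|x_k|$ increasing so fast that $p_1\le1/8$, $p_k\le p_{k-1}/2$ and $A(|x_k|)p_k\le2^{-k}$, and take $x_k$ such that $G^{(k-1)}(x_k)\ll p_k$. Let $F'=\lim F^{(k)}$ and $\mu=\lim\mu_k$. Since $F'\le F^{(k-1)}+(\mu-\mu_{k-1})$,
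\[
G'(x_k)\le G^{(k-1)}(x_k)+((\mu-\mu_{k-1})*H')(x_k)\ll p_k\le F'(x_k).
\]
By Theorem \ref{t:harmonic}, $F'$ has a nonharmonic boundary function.

It remains to identify the domain of attraction. Since $s^2/A(s)$ is of the order of the truncated second moment of $F$ (\cite{Chi}, \S3.1), $np_k\min\{1,|x_k|^2/a_n^2\}\ll2^{-k}$. If $F$ has infinite variance, then $n/a_n^2\to0$, and the sum of these terms over $k$ tends to 0 by dominated convergence. As $\mu$ is symmetric, the characteristic functions satisfy $n(1-\widehat{F'}(t/a_n))=n(1-\widehat F(t/a_n))/2+o(1)$. If $F$ has finite variance, then both $F$ and $F'$ are centered with finite variance. In either case $F'\in\DA_0(\alpha)$ with norming constants of order $a_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Rd}]
For $y\in\Gamma$, there is $n$ with $F^{*n}(-y+B/2)>0$, and $U(x+B)\ge U(x+y+B/2)F^{*n}(-y+B/2)$. Covering $\Gamma\cap rB$ by finitely many sets $y+B/2$ gives
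\begin{align}\label{e:compare}
U(x+rB)\ll_rU(x+B),\qquad x\in\Gamma.
\end{align}
For $|x|>R+1$, $F(x+B)\le U(x+B)-(F^{\le R}*U)(x+B)$. Under (1), Fatou's lemma then gives $\limsup F(x+B)/U(x+B)\le F\{|z|>R\}$ for every $R$, and (2) follows.

Assume (2). The first task is to show that
\begin{align}\label{e:beta-Rd}
\sup_{x\in\Gamma}\frac{(F^{>R}*U)(x+B)}{U(x+B)}\to0,\qquad R\toi.
\end{align}
This is done by following the proof of Proposition \ref{p:tight} with $b\in(0,1/5)$ fixed. Paths of length $n$ are now weighted by $F^{\otimes n}$, and $\PP_x$ is the normalized weight on the paths with sum in $x+B$. Partition $\Gamma$ into cells $I$ using congruent cubes of diameter less than 1, and pick $z_I\in I$. A translate of $B$ meets at most $C=C(d)$ cells. For the cells that meet $\{|z|>R\}$, $F(I)\le\rx\,U(z_I+B)$, where $\rx\to0$ as $R\toi$.

Call a step $t$-rare if its cell has $F$-mass at most $t$. Call a path of length $j$ lean for $I$ if its sum is in $z_I+B$ and fewer than $bj$ of its steps are $F(I)$-rare. In Step 1, the last step is now confined to a translate of $B$, so it contributes at most $CF(I)$. Thus for large $R$, the lean paths have weight at least $U(z_I+B)/2\ge F(I)/(2\rx)$. Steps 2 and 4 concern only random orderings and are unchanged. In Step 3, replacing a first step in $I$ with a lean path for $I$ yields a path with sum in $x+3B$, and a given path and break arise from at most $C$ cells. By \eqref{e:compare}, $\PP_x(E)\ll\rx b^{-2}$. Likewise,
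\[
(F^{>R}*F^{*(n-1)})(x+B)\le\rx\sum_IU(z_I+B)F^{*(n-1)}(x-z_I+2B)\ll\rx\,U(x+B),
\]
which replaces \eqref{e:short}. So the supremum in \eqref{e:beta-Rd} is at most $4b+O(\rx b^{-2})$ for large $R$. This proves \eqref{e:beta-Rd}.

By \eqref{e:compare}, the measures $U(x+\cdot)/U(x+B)$ on $\Gamma$ are vaguely precompact. By \eqref{e:compare}, \eqref{e:beta-Rd} and $U=\delta_0+F*U$, every limit $K$ as $|x|\toi$ satisfies $K=F*K$. By Deny's theorem \cite{Deny}, $K$ is a mixture of the measures $e^{-\ip\theta y}\lambda(\mathrm{d}y)$ with $\int e^{\ip\theta z}F(\mathrm{d}z)=1$. Hence $K$ is a multiple of $\lambda$. The boundary of $B\cap\Gamma$ in $\Gamma$ is $\lambda$-null, so $K(B)=1$, and (1) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:role}(2)]
The example has the form $F=F^{(0)}+\sum_{k\ge1}B_k$, where $F^{(0)}$ gives mass $1/8$ to each of $\pm e_1,\pm e_2$, and the $B_k\ge0$ have finite disjoint supports. A superscript $(k)$ marks the objects attached to $F^{(k)}=F^{(0)}+B_1+\cdots+B_k$. It will be arranged that
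\begin{align}\label{e:bump-small}
\sum_zB_k(z)e^{\ip\theta z}\le2^{-k-3}\qquad\text{for all }\theta\in D^{(k-1)}.
\end{align}
Then $\varphi^{(k)}<3/4$ on $\{|\theta|\le1/2\}$, so all total masses are below $3/4$ and $h^{(k)}(x)\ge|x|/2$.

\emph{Construction of $B_k$.} Write a tilde for the superscript $(k-1)$. Let $\theta^\pm$ maximize $\ip\cdot{\pm e_1}$ on $\tilde D$, whose boundary is a smooth closed curve. Make the following choices in order.
\begin{itemize}[label=$\cdot$]
\item By Dini's theorem, take $R\ge1$ with $\sum_{|y|\le R}\tilde H_R(y)e^{\ip\theta y}\ge3k$ for all $\theta\in\partial\tilde D$. Put $\varepsilon=1/(3R^2)$.
\item Put $M=\sum_v\tilde H(v)e^{\tilde h(v)-\varepsilon|v|}$. It is finite, because \eqref{e:upper} gives $\tilde H(v)\ll(1+|v|)^2e^{-\tilde h(v)}$. Take an integer $r\ge1$ with $e^{r/6}\ge M+2$.
\item Take a $C^1$ curve $\gamma:[0,\infty)\to\partial\tilde D$ with $|\gamma'(s)|\le\varepsilon/s$, which equals $\theta^-$ on $[0,r]$ and $\theta^+$ on some $[r',\infty)$. Take $\ell>r'+R$ with $2e^{-\varepsilon(\ell-R)}\le1/k$.
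\end{itemize}
For $x=x_k=me_1$ with $m$ large, define
\[
B_k(x-v)=\tilde G(x)\,e^{\ip{\gamma(|v|)}v-\varepsilon|v|}\,\cf{|v|\le\ell}.
\]
As $m\toi$, $\tilde G(x)e^{\tilde h(x)}\to0$, since the Green function of a transient walk that generates $\Ints^2$ vanishes at infinity (\cite{Spitzer}, \S24). So the left side of \eqref{e:bump-small} tends to 0 uniformly on $\tilde D$. In particular the mass of $B_k$ tends to 0, and hence $G^{(k)}\to\tilde G$ and $H^{(k)}\to\tilde H$ pointwise. Moreover, $G^{(k)}\le\tilde G+B_k*H^{(k)}$ and $(B_k*\tilde H)(x)\le M\tilde G(x)$.

Consequently $m$ can be taken so large that \eqref{e:bump-small} holds, that the support of $B_k$ avoids $\{|z|\le2R\}$ and the earlier supports, and that
\begin{gather}
G^{(k)}(x_j)<(M_j+2)\,G^{(j-1)}(x_j),\qquad j\le k,\label{e:bump-upper}\\
\tilde G(x-v)\ge\tfrac12\tilde G(x)e^{\ip{\theta^+}v},\qquad|v|\le\ell.\label{e:bump-NS}
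\end{gather}
Here $M_j$ is the constant $M$ of stage $j$, and \eqref{e:bump-NS} comes from Proposition \ref{p:cases}(1).

\emph{The RRT fails.} By \eqref{e:bump-upper} and $\varepsilon\le1/3$, at each stage
\[
G(x+re_1)\ge B_k(x+re_1)=\tilde G(x)e^{(\tilde h(-e_1)-\varepsilon)r}\ge(M+2)\tilde G(x)\ge G(x).
\]
The RRT would give $G((m+1)e_1)/G(me_1)\to e^{-h(e_1)}<1$ as $m\toi$, which is incompatible with this.

\emph{Condition \eqref{e:one-step} holds.} Let $z=x-v$ with $|v|\le\ell$. If $|v|>\ell-R$, then $\gamma(|v|)=\theta^+$, and \eqref{e:bump-NS} gives $F(z)\le G(z)/k$. Let $|v|\le\ell-R$. The gradient of $v\mapsto\ip{\gamma(|v|)}v$ is within $\varepsilon$ of $\gamma(|v|)$, and $|\gamma'|\le\varepsilon$. So for $|y|\le R$,
\[
F(z-y)\ge F(z)\,e^{\ip{\gamma(|v|)}y-\varepsilon(2R+R^2)}\ge e^{-1}F(z)\,e^{\ip{\gamma(|v|)}y}.
\]
By Lemma \ref{l:jump} and the choice of $R$, again $F(z)\le G(z)/k$.

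\emph{Condition \eqref{e:Cramer} holds.} The set $D=\bigcap_kD^{(k)}$ has 0 in its interior. Given $\theta\in\partial D$, there are $t_k\downarrow1$ with $t_k\theta\in\partial D^{(k)}$. By \eqref{e:bump-small}, $\varphi^{(j)}(t_k\theta)\ge1-2^{-j}$ for $j\le k$. Letting $k\toi$ and then $j\toi$ gives $\varphi(\theta)=1$.

Finally, replace $F$ with $F_\theta$ for some $\theta\in\partial D$. This gives a probability distribution and affects none of the three properties.
\end{proof}

\end{document}
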